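\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}

\title{Monochromatic simplices of almost full dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There are at most $n+1$ points in $\R^n$ with all pairwise distances equal to $1$. If we colour $\R^n$ with $r$ colours, the pigeonhole principle gives about $n/r$ such points of one colour. We prove that there are always $n-O(r^{30})$ of them. Thus, for any fixed number of colours, regular simplices are unavoidable in bounded codimension. The colour classes need not be measurable.

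We also prove density versions for finite subsets of $\Q^n$ and for spheres. The main step is to show that if a bounded probability density on the unit sphere of $\R^n$ has the same second moments as the uniform one, then it is positive at $n-O(1)$ pairwise orthogonal vectors.
\end{abstract}

\maketitle

\section{Introduction}

How much room does a configuration need before it becomes unavoidable? On a circle there is almost none. Damásdi, Frankl, Pach and Pálvölgyi \cite{DFPP} showed that two colours suffice to avoid any given inscribed triangle, apart from a single triangle coming from the regular heptagon. In the plane, alternating strips avoid the unit equilateral triangle, but in $\R^3$ every two-colouring contains it \cite{EGMRSS}. In the present paper, we ask how many extra dimensions are needed for larger regular simplices and for more colours.

Let $N(k,r)$ be the smallest $n$ such that every $r$-colouring of $\R^n$ contains $k$ points of the same colour with all pairwise distances equal to $1$. For $k,r\ge2$ we have
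\[
k-1\le N(k,r)\le r(k-1),
\]
where the upper bound comes from the pigeonhole principle, applied to the vertices of a larger regular simplex.

For fixed $k$, the order of magnitude is $\log r$, by the theorems of Frankl and Rödl \cite{FR} and of Larman and Rogers \cite{LR}. The implied constant has been improved several times; see \cite{AKKR} for a recent account and \cite{COSV} for measurable colourings. The work closest to ours is that of Zakharov \cite{Zak}, in which $k$ may grow with the dimension. He proved that a subset of the unit sphere $S^{n-1}$ of measure $\delta\le1/2$ contains $k$ pairwise orthogonal vectors once $n\ge C\max\{k\log\frac1\delta,\log^2\frac1\delta\}$. He also proved that a subset of measure at least $c_0$ contains an orthonormal basis, where $c_0$ is an absolute constant close to $1$. In all upper bounds known to us, even for measurable colourings, the coefficient of $k$ tends to infinity with the number of colours.

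Our main result is that the right coefficient is $1$, and that the colours only contribute an additive term.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $k,r\ge2$ we have
\[
N(k,r)\le k+Cr^{30}.
\]
\end{theorem}

In particular, $N(k,r)=k+O(1)$ for every fixed $r$, and $N(k,r)=(1+o(1))k$ whenever $r=o(k^{1/30})$. By the lower bound for $k=2$, the additive term has to be at least of order $\log r$. We have not tried to optimise the exponent.

It is convenient to change the scale. By a \emph{copy of $\Delta_k$} we mean $k$ points whose pairwise distances are all $\sqrt2$, such as $k$ orthonormal vectors. Theorem \ref{thm:main} follows by taking $\delta=1/r$ in the next statement. Throughout, $C$ and $c$ denote positive absolute constants, which may change from one occurrence to another, and $x\lesssim y$ means $x\le Cy$.

\begin{theorem}\label{thm:finite}
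If $0<\delta<1$ and $n\ge k+C\delta^{-30}$, then there is a non-empty finite set $X\subset\Q^n$ such that every subset of $X$ with at least $\delta|X|$ elements contains a copy of $\Delta_k$.
\end{theorem}

We derive this from a theorem about spheres. Measures on spheres are always normalised to have total mass $1$.

\begin{theorem}\label{thm:sphere}
Let $0<\delta<1$, $R^2\ge1+\delta^6$ and $n\ge k+C\delta^{-30}$. Then every set of measure at least $\delta$ on a sphere of radius $R$ in $\R^n$ contains a copy of $\Delta_k$.
\end{theorem}

For $R=1$ the conclusion is far from true. The double cap $\{y\in S^{n-1}:|y_1|>h/\sqrt n\}$ has measure bounded away from zero as $n\to\infty$, but by Bessel's inequality it contains at most $n/h^2$ pairwise orthogonal vectors. This is an obstruction involving second moments, and we show that, up to a bounded loss, there are no obstructions of any other kind. Call a probability density $g$ on $S^{m-1}$ \emph{isotropic} if $\int g(y)\,yy^T\,d\sigma(y)=I/m$, where $\sigma$ is the uniform measure.

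\begin{theorem}\label{thm:isotropic}
If $g\colon S^{m-1}\to[0,K]$ is an isotropic Borel probability density, then the set $\{g>0\}$ contains at least $m-CK^7$ pairwise orthogonal vectors.
\end{theorem}

\smallskip
To prove Theorem \ref{thm:isotropic}, we choose the vectors one at a time, passing to the orthogonal complement after each choice. This scheme, and the idea of biasing the choice in order to control the second spherical harmonic, appear in \cite{Zak}. The new point is that isotropy can be maintained until the dimension is bounded. The errors made in consecutive steps almost form a martingale, and they can be removed from time to time by reweighting $g$ so slightly that the total effect of all reweightings is a bounded factor. We carry this out in Section \ref{sec:isotropic}, using estimates from Section \ref{sec:slices}. In Section \ref{sec:increment} we prove Theorem \ref{thm:sphere}, by trading the excess radius and boundedly many dimensions for a unit sphere on which our set supports an isotropic density.

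\smallskip
Measurability is a real restriction in problems of this type. For instance, on a circle of unit perimeter a pair of points at irrational arc distance can be avoided with two colours, a fact used in \cite{DFPP}, although no measurable two-colouring does this. For forbidden distances in Euclidean space, measurable obstructions were recently transferred to arbitrary colourings by Davies \cite{Dav} in dimension at least $4$, and by OpenAI \cite{OAI} in the plane. In Section \ref{sec:transfer} we give a direct proof of the transfer that we need for simplices. The use of rational points and lattice spheres follows \cite{Dav}, while the idea of separating the continuous characters from the discontinuous ones goes back to \cite{OAI}. We do not use the results of either paper.

\section{Random slices of a sphere}\label{sec:slices}

Let $U$ be a Euclidean space of dimension $m\ge20$, with unit sphere $S(U)$. For a bounded Borel function $f\colon S(U)\to\R$, put
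\[
a(f)=\int f\,d\sigma,\qquad M(f)=\int f(y)\,(m\,yy^T-I_U)\,d\sigma(y).
\]
Then $M(f)$ is a symmetric operator of trace zero. For operators, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the Hilbert--Schmidt inner product and norm. An operator on a subspace is extended by zero on the orthogonal complement.

Write $f=\sum_{\ell\ge0}f_\ell$ for the expansion into spherical harmonics. The entries of $m\,yy^T-I_U$ are harmonics of degree $2$, and $\int(y^TQy)\,yy^T\,d\sigma=2Q/(m(m+2))$ for symmetric $Q$ of trace zero. Therefore
\begin{equation}\label{eq:f2}
f_2(y)=\frac{m+2}{2}\,y^TM(f)y,\qquad \|f_2\|_2\le\|M(f)\|\le\sqrt2\,\|f_2\|_2.
\end{equation}

For $v\in S(U)$ and $|t|<1$, the \emph{slice} $f^{v,t}$ is the function on $S(v^\perp)$ given by
\[
f^{v,t}(w)=f\big(tv+\sqrt{1-t^2}\,w\big).
\]
We abbreviate $f^{v,0}$ to $f^v$. The quantities $a$ and $M$ of a slice are computed in the $(m-1)$-dimensional space $v^\perp$. If $t$ is fixed and $v$ is uniformly distributed, then $\E\,a(f^{v,t})=a(f)$.

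\begin{lemma}\label{lem:slices}
Let $v$ be uniformly distributed on $S(U)$.
\begin{enumerate}
\item[(i)] If $|t|\le\frac12$, then
\[
\E\Big[\big(a(f^{v,t})-a(f)\big)^2+\|M(f^{v,t})\|^2\Big]\lesssim\|M(f)\|^2+\Big(t^2+\frac1m\Big)\|f\|_2^2.
\]
\item[(ii)] We have $\E\big(a(f^v)-a(f)\big)^2\lesssim m^{-2}\|M(f)\|^2+m^{-4}\|f\|_2^2$.
\item[(iii)] If $M(f)=0$, then $\E\|M(f^v)\|^2\lesssim m^{-2}\|f\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_\ell^m$ be the Gegenbauer polynomial of degree $\ell$ belonging to $S^{m-1}$, normalised by $P^m_\ell(1)=1$. Let $\xi_m$ be a coordinate of a uniform point of $S^{m-2}$; its density is proportional to $(1-s^2)^{(m-4)/2}$. We use the following classical facts, see \cite[Chapters 6 and 9]{AAR}. By the Funk--Hecke formula, $a(f^{v,t})=\sum_\ell P^m_\ell(t)f_\ell(v)$ in $L^2$. The Laplace integral and the product formula state that
\[
P^m_\ell(t)=\E\big(t+i\sqrt{1-t^2}\,\xi_m\big)^\ell,\qquad
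\E\,P^m_\ell\big(t^2+(1-t^2)\xi_m\big)=P^m_\ell(t)^2.
\]
Finally, $(P^m_\ell)'=\frac{\ell(\ell+m-2)}{m-1}P^{m+2}_{\ell-1}$, where the coefficient is at most $\ell^2$.

Put $\rho_m=(t^2+(1-t^2)\xi_m^2)^{1/2}\le1$, so that $|P^m_\ell(t)|\le\E\rho_m^\ell$. For $\ell\ge1$ this gives $P^m_\ell(t)^2\le\E\rho_m^2\lesssim t^2+1/m$, which bounds the first term in (i). Moreover, $P_\ell^m(0)$ vanishes for odd $\ell$, equals $-1/(m-1)$ for $\ell=2$, and has absolute value at most $\E\xi_m^4\lesssim m^{-2}$ for $\ell\ge4$. This proves (ii).

Now let $p=m-1$, and let $w,w'$ be independent uniform points of $S(v^\perp)$. Their inner product $s$ is distributed as $\xi_m$, and
\[
\big\langle p\,ww^T-I_{v^\perp},\;p\,w'w'^T-I_{v^\perp}\big\rangle=p(ps^2-1).
\]
Given $s$, the corresponding two points of $S(U)$ form a uniformly random pair with inner product $t^2+(1-t^2)s$. Hence
\[
\E\|M(f^{v,t})\|^2=\sum_\ell\kappa_\ell\|f_\ell\|_2^2,\qquad
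\kappa_\ell=p\,\E\Big[(p\xi_m^2-1)\,P^m_\ell\big(t^2+(1-t^2)\xi_m\big)\Big].
\]
The second derivative of $(1-s^2)^{m/2}$ is $m(ps^2-1)(1-s^2)^{(m-4)/2}$, so two integrations by parts give
\[
\kappa_\ell=\frac pm(1-t^2)^2\,\E\Big[(1-\xi_m^2)^2\,(P^m_\ell)''\big(t^2+(1-t^2)\xi_m\big)\Big].
\]
In particular, $\kappa_0=\kappa_1=0$. Multiplying the density of $\xi_m$ by $(1-s^2)^2$ gives the density of $\xi_{m+4}$ times a constant smaller than $1$. Thus, by the derivative and product formulas,
\[
0\le\kappa_\ell\le\ell^4P^{m+4}_{\ell-2}(t)^2\le\big(\E\,\ell^2\rho^{\ell-2}\big)^2\qquad(\ell\ge2),
\]
where $\rho=\rho_{m+4}$. So $\kappa_2\le16$, and $\kappa_3=0$ if $t=0$.

If $j\in\{1,2\}$ and $\ell\ge j+2$, then $\ell^2\rho^{\ell-2}\lesssim\rho^j(1-\rho)^{-2}$. Also, $1-\rho\ge\frac12(1-t^2)(1-\xi_{m+4}^2)$, and $\E(1-\xi_{m+4}^2)^{-4}\lesssim1$ for $m\ge20$. By the Cauchy--Schwarz inequality, $\kappa_\ell\lesssim\E\rho^{2j}$. With $j=1$ we get $\kappa_\ell\lesssim t^2+1/m$ for all $\ell\ge3$, which completes (i). With $j=2$ and $t=0$ we get $\kappa_\ell\lesssim m^{-2}$ for all $\ell\ge4$, which proves (iii).
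\end{proof}

\section{Isotropic densities support almost complete bases}\label{sec:isotropic}

In this section, we prove Theorem \ref{thm:isotropic}. We measure the distance of a non-negative function $g$ from being an isotropic probability density by its \emph{defect}
\[
D(g)=(a(g)-1)^2+\|M(g)\|^2.
\]
In the next two lemmas, $\dim U=m\ge20$, $K\ge1$, and $g\colon S(U)\to[0,K]$ is a Borel function. First we show that a small defect can be removed without enlarging the set $\{g>0\}$.

\begin{lemma}\label{lem:correction}
If $D(g)\le cK^{-4}$, then there is an isotropic Borel probability density $\tilde g$ such that $|\tilde g-g|\le CK^2\sqrt{D(g)}\;g$ at every point.
\end{lemma}

\begin{proof}
Let $G$ be a standard Gaussian vector in $U$. The Carbery--Wright inequality \cite{CW} states that $\Pr\big(|q(G)|\le\varepsilon\|q(G)\|_2\big)\lesssim\sqrt\varepsilon$ for every non-zero polynomial $q$ of degree at most $2$. Let $Q\ne0$ be symmetric with trace zero, so that $\|G^TQG\|_2=\sqrt2\,\|Q\|$. The event $|G|^2\le2m$ has probability at least $1/2$ and is independent of $G/|G|$. Consequently,
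\[
\sigma\{y:|m\,y^TQy|\le\varepsilon\|Q\|\}\lesssim\sqrt\varepsilon.
\]
If $\varepsilon$ is a small constant multiple of $K^{-2}$, the integral of $g$ over this set is at most $1/4$. As $a(g)\ge1/2$, we obtain
\[
\int g(y)\,|m\,y^TQy|\,d\sigma(y)\ge c_1K^{-2}\|Q\|
\]
for an absolute constant $c_1>0$. The left-hand side is the support function of the convex set $\{M(g\varphi):\varphi\text{ Borel},\ |\varphi|\le1\}$ in the space of symmetric operators of trace zero. This set therefore contains the open ball of radius $c_1K^{-2}$ about the origin. By scaling, there is a Borel function $\varphi$ with $M(g\varphi)=-M(g)$ and $|\varphi|\lesssim K^2\|M(g)\|$.

If $c$ is small, then $g(1+\varphi)$ is non-negative. Its operator $M$ vanishes, and its integral is $1+O(K^2\sqrt{D(g)})$. Dividing by this integral gives $\tilde g$.
\end{proof}

Next we show that one vector can be chosen at a very small cost in the defect.

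\begin{lemma}\label{lem:step}
If $D(g)\le1/4$, then there is a $v\in S(U)$ with $g(v)>0$ and
\[
D(g^v)\le\Big(1+\frac{CK}{m}\Big)D(g)+\frac{CK^2}{m^2}.
\]
\end{lemma}

\begin{proof}
Write $a,M,D$ for $a(g),M(g),D(g)$. Then $\frac12\le a\le\frac32$ and $\|g\|_2^2\lesssim K$. Put $b(v)=a(g^v)-a$ and
\[
Z=(a-1,M),\qquad Z(v)=\big(a(g^v)-1,M(g^v)\big).
\]
These vectors belong to the same Euclidean space, and their squared norms are $D$ and $D(g^v)$. Let $\E_g$ denote expectation when $v$ is chosen with density $g/a$. We estimate the mean and the second moment of $Z(v)-Z$.

By Lemma \ref{lem:slices}(ii), $\|b\|_2\lesssim\sqrt D/m+\sqrt K/m^2$, and clearly $|\E_gb|\lesssim K\|b\|_2$. Let $(v,y)$ be a uniformly random pair of orthogonal unit vectors. Its distribution does not change when $v$ and $y$ are exchanged, so
\begin{align*}
a\,\E_gM(g^v)&=\E\Big[g(v)g(y)\big((m-1)yy^T-I_U+vv^T\big)\Big]\\
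&=\E\Big[g(v)g(y)\big(m\,yy^T-I_U\big)\Big]=M\big(g\cdot(a+b)\big)=aM+M(gb).
\end{align*}
By \eqref{eq:f2}, $\|M(gb)\|\lesssim K\|b\|_2$. Hence
\begin{equation}\label{eq:drift}
\|\E_gZ(v)-Z\|\lesssim\frac{K\sqrt D}{m}+\frac{K^{3/2}}{m^2}.
\end{equation}

For the second moment, write $g=g_2+h$, where $M(h)=0$ and $\|h\|_2^2\lesssim K$. Let $P=I_U-vv^T$. Since $\tr(PMP)=-v^TMv$, applying \eqref{eq:f2} in $U$ and in $v^\perp$ gives
\[
M\big((g_2)^v\big)=\frac{m+2}{m+1}\Big(PMP+\frac{v^TMv}{m-1}\,P\Big).
\]
This operator is at distance $O(|Mv|+\|M\|/m)$ from $M$. For uniform $v$ we have $\E|Mv|^2=\|M\|^2/m$, and Lemma \ref{lem:slices}(iii) gives $\E\|M(h^v)\|^2\lesssim K/m^2$. Together with the bound on $\|b\|_2$ and the inequality $g/a\le2K$, these show that
\begin{equation}\label{eq:variance}
\E_g\|Z(v)-Z\|^2\lesssim\frac{KD}{m}+\frac{K^2}{m^2}.
\end{equation}
Substituting \eqref{eq:drift} and \eqref{eq:variance} into
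\[
\E_gD(g^v)=D+2\langle Z,\E_gZ(v)-Z\rangle+\E_g\|Z(v)-Z\|^2,
\]
we see that the required inequality holds on average. It therefore holds for some $v$ with $g(v)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isotropic}]
Note that $K\ge1$. Put $A=\{g>0\}$, $L=2K$ and $m_0=C_0L^7$, where $C_0$ is a large absolute constant. We choose pairwise orthogonal vectors of $A$ in rounds. At the start of a round, let $d$ be the dimension of the orthogonal complement of the vectors chosen so far. On the unit sphere of this complement we will have an isotropic probability density which vanishes outside $A$ and is bounded by $L$. We stop if $d<m_0$, in which case we have enough vectors.

Otherwise, apply Lemma \ref{lem:step}, with $L$ in place of $K$, successively $\lfloor d/L\rfloor$ times. Each time we add $v$ to our collection and replace the function by its restriction to $v^\perp$. The dimension stays at least $d/2$, and the defect starts from $0$. So after $i\le d/L$ steps the defect is at most
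\[
i\Big(1+\frac{2CL}{d}\Big)^i\,\frac{4CL^2}{d^2}\lesssim\frac Ld.
\]
As $d\ge C_0L^7$, the hypothesis of Lemma \ref{lem:step} holds throughout, and that of Lemma \ref{lem:correction} holds at the end. We finish the round by applying Lemma \ref{lem:correction}. This restores isotropy, and multiplies the supremum of the function by at most $1+CL^{5/2}d^{-1/2}$.

It remains to check that the supremum never exceeds $L$. Each round multiplies $d$ by at most $1-1/(2L)$, so the sum of $d^{-1/2}$ over the rounds performed so far is $O(Lm_0^{-1/2})$. Thus the supremum is at most $K\exp(CL^{7/2}m_0^{-1/2})\le2K$, provided that $C_0$ is large enough.
\end{proof}

\section{Dense sets have isotropic slices}\label{sec:increment}

In this section, we prove Theorem \ref{thm:sphere} by a density increment argument. If $M(f)$ is not small, we find a slice on which $f$ has larger mean. It is important that this costs only one dimension and very little of the radius, even if $M(f)$ has large rank.

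\begin{lemma}\label{lem:increment}
Let $\dim U=m\ge20$ and $0<\lambda\le1$. Let $f\colon S(U)\to[0,1]$ be a Borel function, and write $M=M(f)$. There is a random pair $(v,t)\in S(U)\times(-1,1)$ with the following properties.
\begin{enumerate}
\item[(i)] If $M$ has an eigenvalue of absolute value at least $\lambda$, then
\[
\E\,a(f^{v,t})\ge a(f)+c\lambda^2\qquad\text{and}\qquad\E t^2\lesssim1/m.
\]
\item[(ii)] Otherwise,
\[
\E\,a(f^{v,t})\ge a(f)+c\|M\|^2\qquad\text{and}\qquad\E t^2\lesssim\lambda+1/m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be symmetric with $\|Q\|\le1/2$. Let $G_Q$ be a centred Gaussian vector with covariance $I_U+Q$, and let $p$ be its density with respect to the law of the standard Gaussian vector $G$. Put $h(x)=\frac12(x^TQx-\tr Q)$. Diagonalising $Q$, we find that
\[
\E\,h(G)=0,\qquad\E\,p(G)h(G)=\E\,h(G)^2=\tfrac12\|Q\|^2,\qquad\E\,p(G)^2=\det(I_U-Q^2)^{-1/2}.
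\]
Therefore
\[
\E\big(p(G)-1-h(G)\big)^2=\det(I_U-Q^2)^{-1/2}-1-\tfrac12\|Q\|^2\lesssim\|Q\|^4.
\]
Since $|G|$ and $G/|G|$ are independent, $\E f(G/|G|)h(G)=\frac12\langle M,Q\rangle$. Thus the random point $Y=G_Q/|G_Q|$ satisfies
\begin{equation}\label{eq:tilt}
\E f(Y)\ge a(f)+\tfrac12\langle M,Q\rangle-C\|Q\|^2.
\end{equation}
In both cases we express the law of $Y$ as a mixture of uniform measures on slices. Let $\gamma\le1/4$ be a small positive absolute constant.

\textbf{Case (i).} Let $v$ be a unit eigenvector for the given eigenvalue, and let $Q=\pm\gamma\lambda\,vv^T$, with the sign of that eigenvalue. The gain in \eqref{eq:tilt} is at least $c\lambda^2$. The law of $Y$ is invariant under the orthogonal maps fixing $v$. Hence, given $t=\langle Y,v\rangle$, the point $Y$ is uniform on the corresponding slice, and $\E f(Y)=\E\,a(f^{v,t})$. We have
\begin{equation}\label{eq:t}
t^2\le\frac{\langle G_Q,v\rangle^2}{|G_Q-\langle G_Q,v\rangle v|^2}.
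\end{equation}
The denominator is a $\chi^2$ variable with $m-1$ degrees of freedom, independent of the numerator, and its reciprocal has mean $1/(m-3)$. So $\E t^2\lesssim1/m$.

\textbf{Case (ii).} Let $Q=\gamma M$; this is allowed since $\|M\|\le\sqrt2$. The gain in \eqref{eq:tilt} is at least $c\|M\|^2$. As $M+\lambda I_U$ is positive definite, we can write
\[
G_Q=s+\sqrt{1-\gamma\lambda}\;G,
\]
where $s$ is a centred Gaussian vector with covariance $\gamma(M+\lambda I_U)$, independent of $G$. Put $v=s/|s|$ and $t=\langle Y,v\rangle$. Given $s$, the law of $Y$ is invariant under the orthogonal maps fixing $v$, so again $\E f(Y)=\E\,a(f^{v,t})$. Since $\tr M=0$, we have $\E|s|^2=\gamma\lambda m$. Using \eqref{eq:t} conditionally on $s$, we get
\[
\E t^2\le\frac{\E|s|^2+1}{(1-\gamma\lambda)(m-3)}\lesssim\lambda+\frac1m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
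By discarding a null set, we may assume that the given set $A$ is Borel. Put
\[
\eta=c_1\delta^3,\qquad\beta=\eta^2,\qquad\lambda=c_2\eta^4,
\]
where $c_1,c_2>0$ are small absolute constants. For a sphere $S$ of any dimension in $\R^n$, let $R(S)$ be its radius. Identify $S$ with a unit sphere by translating and scaling, and write $a(S)$ and $M(S)$ for the values of $a$ and $M$ at the indicator function of $A\cap S$. Slicing with parameter $t$ multiplies $R(S)^2$ by $1-t^2$.

As $R^2\ge1+\beta$, averaging over $v$ gives a slice $S_0$ of the original sphere with $R(S_0)^2=1+\beta$ and $a(S_0)\ge\delta$. Starting from $S_0$, we pass to successive slices so as to increase
\[
V(S)=a(S)+R(S)^2/\beta.
\]
Suppose that the current sphere $S$ spans an affine space of dimension $m\ge n/2$, and that $\|M(S)\|>\eta$. For the random slice of Lemma \ref{lem:increment}, the expected increase of $V$ is at least
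\[
c\lambda^2-\frac{C}{\beta m}\quad\text{in case (i)},\qquad\qquad
c\eta^2-\frac{C\lambda}{\beta}-\frac{C}{\beta m}\quad\text{in case (ii)}.
\]
Here $\lambda/\beta=c_2\eta^2$, and $1/(\beta\lambda^2)$ is a constant multiple of $\delta^{-30}$. If $c_2$ is small and the constant in the theorem is large, both expressions are at least $c\lambda^2/4$. Pass to a slice which achieves this increase.

The radius never increases, so $V\le1+R(S_0)^2/\beta\le V(S_0)+1$ throughout. Hence there are only $O(\lambda^{-2})=O(\delta^{-24})$ steps, and in particular the condition $m\ge n/2$ is never violated. We arrive at a sphere $S$ with $\|M(S)\|\le\eta$. From $V(S)\ge V(S_0)$, together with $R(S)\le R(S_0)$ and $a(S)\le1$, we get
\[
a(S)\ge\delta\qquad\text{and}\qquad1\le R(S)^2\le1+\beta.
\]

Now slice once more, with $t^2=1-R(S)^{-2}\le\beta$. Since $1/m\le\beta=\eta^2$, Lemma \ref{lem:slices}(i) gives a sphere $S'$ of radius exactly $1$ with $|a(S')-a(S)|\lesssim\eta$ and $\|M(S')\|\lesssim\eta$. If $c_1$ is small, then $a(S')\ge\delta/2$. The function $g=1_A/a(S')$ on $S'$ is bounded by $K=2/\delta$, and
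\[
D(g)\lesssim\eta^2/\delta^2=c_1^2\delta^4.
\]
For small $c_1$, Lemma \ref{lem:correction} turns $g$ into an isotropic probability density which vanishes outside $A$ and is bounded by $O(1/\delta)$. By Theorem \ref{thm:isotropic}, the set $A\cap S'$ contains $n-O(\delta^{-24})-O(\delta^{-7})\ge k$ points which are pairwise orthogonal as seen from the centre of $S'$. Any $k$ of them form a copy of $\Delta_k$.
\end{proof}

\section{Arbitrary colourings}\label{sec:transfer}

In this section, we deduce Theorem \ref{thm:finite} from Theorem \ref{thm:sphere}. Regard $\Q^n$ as a discrete group, and write $e(x)=e^{2\pi ix}$. If $(T_u)_{u\in\Q^n}$ is a unitary representation, each vector $\psi$ has a \emph{spectral measure} $\nu$ on the compact group of characters of $\Q^n$, determined by $\langle T_u\psi,\psi\rangle=\int\chi(u)\,d\nu(\chi)$.

Call a character \emph{continuous} if it has the form $u\mapsto e(\langle\xi,u\rangle)$ with $\xi\in\R^n$. For $w\in\Q^n$, let $E(w)$ be the set of characters which are continuous along $w$, in the sense that for some $\xi\in\R$ we have $\chi(xw)=e(\xi x)$ for all $x\in\Q$. The set of continuous characters and the sets $E(w)$ are $\sigma$-compact, hence Borel.

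\subsection{Short vectors of equal length}

The next lemma removes the contribution of the characters outside $E(w)$ by averaging over a small sphere.

\begin{lemma}\label{lem:weyl}
Let $w_1,\dots,w_4\in\Q^n$ be orthonormal, let $\psi$ have spectral measure $\nu$, and let $\varepsilon>0$. There is a non-empty finite set $Y$ of rational vectors in the span of $w_1,\dots,w_4$, all of the same length $\ell\in(0,\varepsilon]$, such that
\[
\Big\|\frac1{|Y|}\sum_{y\in Y}T_y\psi\Big\|^2\le C\nu(E(w_1))+\varepsilon.
\]
\end{lemma}

\begin{proof}
Let $J=j!$ and $L=\lfloor\varepsilon J/2\rfloor$, where $j$ will tend to infinity. For $1\le s\le4L^2$, let $Y_s$ consist of the vectors $J^{-1}\sum_ix_iw_i$ with $x\in\{1,\dots,L\}^4$ and $|x|^2=s$. These vectors have length $\sqrt s/J\le\varepsilon$. Put $\psi_s=\sum_{y\in Y_s}T_y\psi$. As $\sum_s|Y_s|=L^4$, the smallest value of $\|\psi_s\|^2/|Y_s|^2$ over the non-empty $Y_s$ is at most
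\begin{equation}\label{eq:weyl}
\Big(\frac1{L^4}\sum_s\|\psi_s\|\Big)^2\le\frac4{L^6}\sum_s\|\psi_s\|^2
=\frac4{L^6}\int\!\!\int_0^1\prod_{i=1}^4|W(\alpha,\theta_i)|^2\,d\alpha\,d\nu(\chi),
\end{equation}
where $e(\theta_i)=\chi(w_i/J)$ and $W(\alpha,\theta)=\sum_{x=1}^Le(\alpha x^2+\theta x)$.

The integral over $\alpha$ of the three factors with $i\ge2$ is at most the number of pairs $x,x'\in\{1,\dots,L\}^3$ with $|x|=|x'|$. This number is $O(L^4)$. Indeed, there are $L^3$ pairs with $x=x'$. For the others, write $x-x'=dh$, where $d\ge1$ and $h$ is a primitive integer vector, and let $q=\max_i|h_i|\le L/d$. Suppose, say, that $|h_1|=q$. The vector $x+x'$ is orthogonal to $h$, so it is determined by its last two coordinates. These lie in a subgroup of $\Z^2$ of index $q$ that contains $q\Z^2$, which leaves $O(L^2/q)$ possibilities. There are $O(q^2)$ vectors $h$ for each $q$, and $\sum_d\sum_{q\le L/d}qL^2\lesssim L^4$.

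Thus \eqref{eq:weyl} is at most a constant times
\[
\int\sup_\alpha\big|L^{-1}W(\alpha,\theta_1)\big|^2\,d\nu(\chi).
\]
The integrand is at most $1$. By dominated convergence, it suffices to show that it tends to $0$ as $j\to\infty$ for every $\chi\notin E(w_1)$.

We use Weyl's inequality in the following form, see \cite[Proposition 4.3]{GT}. For every $\kappa>0$ there is a $B$ such that if $|W(\alpha,\theta)|\ge\kappa L$, then $q\theta$ is within $B/L$ of an integer for some integer $1\le q\le B$. Suppose that the integrand does not tend to $0$ at $\chi$. Then for some fixed $q$ and infinitely many $j$ we have $\chi(qw_1/J)=e(q\xi_j/J)$, where the real numbers $\xi_j$ are bounded. Pass to a subsequence along which $\xi_j\to\xi$. Every rational $x$ is an integer multiple of $q/J$ for all large $j$, and then $\chi(xw_1)=e(\xi_jx)$. So $\chi(xw_1)=e(\xi x)$ for all $x\in\Q$, that is, $\chi\in E(w_1)$.
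\end{proof}

\subsection{From spheres to finite sets}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We may assume that Theorem \ref{thm:sphere} applies and that $n\ge k+7$. Suppose that the statement fails. Then each set $X_j=\frac1{j!}\Z^n\cap[-j,j]^n$ has a subset $A_j$ with at least $\delta|X_j|$ elements and no copy of $\Delta_k$.

We use Furstenberg's correspondence principle. On the compact space $\Omega=\{0,1\}^{\Q^n}$, consider the law of the indicator function of $A_j-x$, where $x$ is uniform in $X_j$. Let $\mu$ be a weak limit of a subsequence of these laws. Since $|X_j\triangle(X_j+u)|=o(|X_j|)$ for every $u\in\Q^n$, the measure $\mu$ is invariant under translations. Let $(T_uF)(\omega)=F(\omega(\cdot+u))$ be the resulting unitary operators on $L^2(\mu)$, and let $\varphi(\omega)=\omega(0)$. Then $\int\varphi\,d\mu\ge\delta$, and
\begin{equation}\label{eq:zero}
\int\prod_{i=1}^kT_{u_i}\varphi\,d\mu=0\qquad\text{for all orthonormal }u_1,\dots,u_k\in\Q^n.
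\end{equation}

Let $\mathcal H$ be the closed subspace of those $F\in L^2(\mu)$ for which $u\mapsto T_uF$ is continuous with respect to the Euclidean metric on $\Q^n$. These are exactly the functions whose spectral measure is carried by the continuous characters. One direction follows from dominated convergence. For the other, $u\mapsto\langle T_uF,F\rangle$ is uniformly continuous, so it extends to a continuous positive definite function on $\R^n$, and Bochner's theorem applies.

Write $\varphi=f+\psi$, where $f$ is the orthogonal projection of $\varphi$ onto $\mathcal H$. By the spectral theorem, the spectral measure $\nu$ of $\psi$ gives no mass to the continuous characters. As $\mathcal H$ contains the constants, $\int f\,d\mu\ge\delta$. Furthermore, $0\le f\le1$. Indeed, replacing each value of $f$ by the nearest point of $[0,1]$ gives an element of $\mathcal H$ which is at least as close to $\varphi$.

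The map $u\mapsto T_uf$ extends to a uniformly continuous map $u\mapsto f_u$ from $\R^n$ to $L^2(\mu)$, with $0\le f_u\le1$ and $\int f_u\,d\mu\ge\delta$. The function
\[
\Lambda(u_1,\dots,u_k)=\int\prod_{i=1}^kf_{u_i}\,d\mu
\]
is continuous on $(\R^n)^k$. It is invariant under simultaneous translation by rational vectors, and hence by all vectors.

\begin{claim}\label{claim:positive}
There are orthonormal $u_1,\dots,u_k\in\R^n$ with $\Lambda(u_1,\dots,u_k)>0$.
\end{claim}

Every copy of $\Delta_k$ in $\R^n$ is a translate of an orthonormal system, so it is enough to find a copy on which $\Lambda$ is positive. Let $S$ be the sphere of radius $2$ about the origin, and fix a copy $p_1,\dots,p_k$ of $\Delta_k$ on $S$. Every copy on $S$ is the image of this one under some $\rho\in O(n)$. Suppose that $\Lambda$ vanishes on all of them. By continuity of $u\mapsto f_u$, we can choose the representatives $f_u(\omega)$ to be jointly measurable on $S\times\Omega$. By Fubini's theorem, there is an $\omega$ such that the set $A=\{u\in S:f_u(\omega)>0\}$ has measure at least $\delta$, while the set of $\rho\in O(n)$ with $\rho p_1,\dots,\rho p_k\in A$ is null.

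Theorem \ref{thm:sphere}, applied to the set of Lebesgue density points of $A$, gives a $\rho_0$ such that every $\rho_0p_i$ is a density point of $A$. Choose $\rho$ uniformly from the ball of radius $\varepsilon$ about $\rho_0$ in $O(n)$. As $\rho\mapsto\rho p_i$ is a submersion, the law of $\rho p_i$ is at most $O_n(1)$ times the uniform measure on a cap of radius $O_n(\varepsilon)$ about $\rho_0p_i$. Hence, with probability tending to $1$ as $\varepsilon\to0$, all the points $\rho p_i$ lie in $A$. This contradiction proves the claim.

\smallskip
Fix $\gamma>0$ smaller than the value of $\Lambda$ given by Claim \ref{claim:positive}. For a character $\chi$, the set $\{w\in\Q^n:\chi\in E(w)\}$ is a subspace of $\Q^n$, and it is a proper subspace unless $\chi$ is continuous. There are only countably many subspaces of $\Q^n$, so finitely many proper ones account for all but an arbitrarily small part of $\nu$. Hence there is a finite union $Z$ of proper subspaces of $\R^n$ such that
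\begin{equation}\label{eq:generic}
C\nu(E(w))<(\gamma/k)^2\qquad\text{for every }w\in\Q^n\setminus Z,
\end{equation}
where $C$ is the constant of Lemma \ref{lem:weyl}.

We now replace $f$ by $\varphi$ at one vertex after another. For a rational orthonormal basis $\underline u=(u_1,\dots,u_n)$ and $0\le j\le k$, put
\[
H_j(\underline u)=\int\prod_{i\le j}T_{u_i}\varphi\prod_{j<i\le k}f_{u_i}\,d\mu.
\]

\begin{claim}\label{claim:hybrid}
For every $0\le j\le k$ there is a rational orthonormal basis $\underline u$ with $u_n\notin Z$ and $H_j(\underline u)>\gamma(1-j/k)$.
\end{claim}

Every orthogonal map is a product of reflections, and their normal vectors can be approximated by rational vectors. So rational orthogonal matrices are dense in $O(n)$, and the case $j=0$ follows from Claim \ref{claim:positive}.

Suppose that $\underline u$ works for $j-1$. Apply Lemma \ref{lem:weyl} to $u_n,u_{n-1},u_{n-2},u_{n-3}$ with a small $\varepsilon$. By \eqref{eq:generic}, we obtain a set $Y$ of vectors of length $\ell\le\varepsilon$ with
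\begin{equation}\label{eq:small}
\Big\|\frac1{|Y|}\sum_{y\in Y}T_y\psi\Big\|_2\le\frac\gamma k.
\end{equation}
Consider the sphere of radius $\sqrt{1-\ell^2}$ in the span of $u_j,u_{n-4},u_{n-5},u_{n-6}$. As $\ell^2$ is rational, Lagrange's four-square theorem gives a rational point on this sphere, and therefore its rational points are dense in it. Choose one of them, $z$, with $|z-u_j|\le2\varepsilon$.

For each $y\in Y$, the vector $z+y$ is a rational unit vector, orthogonal to $u_1,\dots,u_{j-1}$ and within $3\varepsilon$ of $u_j$. Reflect first in $u_j^\perp$ and then in $(u_j+z+y)^\perp$. The resulting rational rotation fixes $u_1,\dots,u_{j-1}$, sends $u_j$ to $z+y$, and is within $O(\varepsilon)$ of the identity. Let $\underline u^y$ be the image of $\underline u$. Since $Z$ is closed, the last vector of $\underline u^y$ is not in $Z$ if $\varepsilon$ is small. Put
\[
F=\prod_{i<j}T_{u_i}\varphi\prod_{j<i\le k}f_{u_i},
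\]
which takes values in $[0,1]$ and does not depend on $y$. By the continuity of $u\mapsto f_u$,
\[
H_j(\underline u^y)=\int F\,T_{z+y}\varphi\,d\mu+o(1)=H_{j-1}(\underline u)+\int F\,T_zT_y\psi\,d\mu+o(1)
\]
as $\varepsilon\to0$, uniformly in $y\in Y$. By \eqref{eq:small}, the average of the last integral over $y\in Y$ is at least $-\gamma/k$. The inequality for $H_{j-1}(\underline u)$ is strict, so for small enough $\varepsilon$ one of the bases $\underline u^y$ works for $j$. This proves the claim.

\smallskip
For $j=k$, Claim \ref{claim:hybrid} gives $H_k(\underline u)>0$, contradicting \eqref{eq:zero}.
\end{proof}

\section{Concluding Remarks}

In Theorem \ref{thm:sphere}, the loss in dimension has to depend on $\delta$, however large $n$ is.

\begin{observation}
For every $R>1$ and every positive integer $j$ there is a $\delta>0$ such that, for all large $n$, the sphere of radius $R$ in $\R^n$ has a subset of measure at least $\delta$ with no copy of $\Delta_{n-j+2}$.
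\end{observation}

\begin{proof}
Take the points with $y_1^2+\dots+y_j^2<1/(n+1)$. The measure of this set has a positive limit as $n\to\infty$. Suppose that it contains a copy $p_1,\dots,p_k$ of $\Delta_k$, where $k=n-j+2$, and let $o$ be its centroid. The operator $\sum_i(p_i-o)(p_i-o)^T$ is the orthogonal projection onto a subspace of dimension $n-j+1$. This subspace contains a unit vector $w$ supported on the first $j$ coordinates. Then
\[
1=\sum_i\langle p_i-o,w\rangle^2\le\sum_i\langle p_i,w\rangle^2<\frac{k}{n+1}\le1,
\]
a contradiction.
\end{proof}

We know of no similar obstruction for colourings of the whole space, and our method does not decide whether the remaining bounded gap is necessary there.

\begin{problem}
Is it true that for every $r$ we have $N(k,r)=k-1$ for all sufficiently large $k$?
\end{problem}

Finally, $\sup_k(N(k,r)-k)$ is finite by Theorem \ref{thm:main}, and its order of magnitude lies between $\log r$ and $r^{30}$. A polynomial loss enters our proof in Lemma \ref{lem:correction}, because a set of small measure may lie in a thin neighbourhood of a quadric. We expect the truth to be close to the lower bound.

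\begin{conjecture}
There is an absolute constant $C$ such that $N(k,r)\le k+C\log r$ for all $k,r\ge2$.
\end{conjecture}

\end{document}
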